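\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{sect}{}[section]
\newcommand{\Inn}{\mathop{\rm Inn}\nolimits}
\newcommand{\Col}{\mathop{\rm Col}\nolimits}
\newcommand{\Fix}{\mathop{\rm Fix}\nolimits}
\newcommand{\Hom}{\mathop{\rm Hom}\nolimits}
\newcommand{\tr}{\mathop{\rm tr}\nolimits}

\begin{document}

\title{The Complexity of Quandle Colorings and Cocycle Invariants of Knots}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Kuperberg and Samperton proved that counting the colorings of a knot by a
non-abelian finite simple group is $\#$P-complete. We determine the
complexity of this problem for every finite group and every finite quandle.
If each connected subquandle is an iterated covering of an Alexander quandle,
then the number of colorings and all $2$-cocycle invariants with finite
coefficients are computable in polynomial time. In every other case they are
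all $\#$P-hard. The hard cases include solvable groups, such as the symmetric
group on four letters. The proof uses Burau matrices and closed braids whose
color period is prime to the order of the group.

\vspace{5mm}

{\bf MSC}: Primary 57K12, 68Q17; Secondary 57K10, 20F36.
\end{abstract}

\section{Introduction}

In \cite{CJKS}, Carter, Jelsovsky, Kamada and Saito evaluated the state-sum
invariants of \cite{CJKLS} by letting a braid act on vectors of colors. For an
Alexander quandle this action is given by Burau matrices, so the colorings can
be counted by linear algebra. At the other extreme, Kuperberg and Samperton
\cite{KS} proved that counting the colorings of a knot by a non-trivial
conjugacy class of a non-abelian finite simple group is $\#$P-complete. Krovi
and Russell \cite{KR} had earlier proved hardness for links and certain
classes in alternating groups. Between these extremes the complexity has
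remained open. In particular, we know of no earlier hardness theorem for knots
and a solvable group.

Here we settle the problem for all finite groups and quandles. Suppose that a
finite group $G$ is generated by the conjugates of $m$, and consider the
homomorphisms from a knot group to $G$ that send a meridian to $m$. If $G$
becomes metabelian after its center is repeatedly factored out, then they can
be counted in polynomial time, even with the image of the longitude
prescribed. Otherwise counting them is $\#$P-complete
(Theorem~\ref{groupthm}). For quandles, the dividing line is the class of
iterated coverings of Alexander quandles, and it is the same for every
$2$-cocycle (Theorem~\ref{quandlethm}). The proof uses neither the theorem of
\cite{KS} nor the classification of finite simple groups.

The main tool comes from the treatment of torus knots in \cite{CJKS}. There a
braid has a finite color period, and repeating the braid a suitable multiple
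of this period cancels its cocycle weights. We repeat a braid just often
enough to remove from its period the primes that divide $|G|$. The closure is
still a knot, and it keeps any colorings that were prescribed in advance. In
addition, its longitude is trivial in every coloring, and certain obstructions
to lifting colorings vanish. Copies of this knot can then be coupled along the
edges of a graph in such a way that the number of colorings is the partition
function of a spin model. A theorem of Bulatov and Grohe \cite{BG} finishes
the proof.

Several other ingredients are borrowed. The passage between quandles, groups
and state-sums follows Eisermann \cite{Eis}; see also \cite{CENS,CDS}. The
first step of Lemma~\ref{test} is the block argument of Conway and Parker
\cite[Appendix]{FV}, and knots with a prescribed finite quotient were
constructed in \cite{GA,Johnson}. Our couplings are infections by string links
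\cite{CFT}, and those of Section~\ref{nilsec} are braid versions of null
claspers \cite{GR}. The quadratic nature of $2$-cocycles of Alexander quandles
goes back to Clauwens \cite{Clauwens}. Complexity dichotomies for quantum
invariants, where the input is an arbitrary closed $3$-manifold, are the
subject of \cite{BS,Galindo}.

\begin{sect}{\bf Organization.\ }{\rm
Section~\ref{defsec} contains the definitions and the two main theorems. The
polynomial time algorithm is given in Section~\ref{burausec}. In
Section~\ref{periodsec} we use color periods to construct test knots, and in
Section~\ref{netsec} we join test knots into networks. Hardness is proved in
Section~\ref{nonnilsec} when the commutator subgroup is not nilpotent, and in
Section~\ref{nilsec} when it is. Quandles, cocycle invariants and knotted
spheres are treated in Section~\ref{quandlesec}.
}\end{sect}

\section{Definitions of Coloring Invariants}
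\label{defsec}

\begin{sect}{\bf Definition.\ }{\rm
A {\it rack} is a set $X$ with an operation $*$ such that each map
$R_y:x\mapsto x*y$ is an automorphism of $(X,*)$. It is a {\it quandle} if
also $x*x=x$ for all $x$. The maps $R_y$ generate the group $\Inn X$, which
acts on the right, and $X$ is {\it connected} if this action is transitive.

A group is a quandle under $x*y=x^y=y^{-1}xy$. A ${\bf Z}[T,T^{-1}]$-module is
an {\it Alexander quandle} under $x*y=Tx+(1-T)y$. It is connected if $1-T$ is
invertible. A surjective quandle homomorphism $f$ is a {\it covering} if
$f(y)=f(y')$ implies $R_y=R_{y'}$. An {\it iterated covering} is a composite
of finitely many coverings.
}\end{sect}

\begin{sect}{\bf Definition.\ }{\rm
A {\it coloring} of an oriented diagram by $X$ assigns elements of $X$ to the
arcs, subject to the following rule. If an over-arc of color $y$ points
downward and the under-arc on the left has color $x$, then the under-arc on
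the right has color $x*y$. Put $\epsilon=1$ at this crossing if the
under-strand runs from left to right, and $\epsilon=-1$ otherwise.

Braids are oriented downward. The braid group $B_k$ acts on the {\it color
vectors} $X^k$ on the right, with $\sigma_i$ replacing the entries $(x,y)$ in
positions $i,i+1$ by $(y,x*y)$. The colorings of a closed braid are its fixed
vectors. When $X$ is a group, the action preserves the product of the entries.

The number of colorings of a knot $K$ is denoted by $\Col_X(K)$. Let $A$ be a
finite abelian group. A function $\phi:X\times X\to A$ is a {\it $2$-cocycle}
if $(x,a)*(y,b)=(x*y,a\phi(x,y))$ makes $X\times A$ a quandle. The {\it
cocycle invariant} of \cite{CJKLS} is
$$\Phi_\phi(K)=\sum_{\rm colorings}\ \prod_{\rm crossings}
\phi(x,y)^{\epsilon}\ \in{\bf Z}[A].$$
The sum of its coefficients is $\Col_X(K)$.
}\end{sect}

\begin{sect}{\bf Definition.\ }{\rm
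Let $G$ be a finite group. In a diagram colored by $G$, the {\it transport}
along a string is the product, in order, of the elements $y^\epsilon$ at the
crossings where the string passes under. The terminal color of the string is
its initial color conjugated by the transport.

Cutting a knot diagram at a base arc gives a {\it long knot}. In any coloring
of a long knot by $G$ the two ends have the same color, because any one
Wirtinger relation follows from the others. For $m\in G$, a {\it based
coloring} by $(G,m)$ is a coloring in which the base arc has color $m$. If
$\pi$ is the knot group, with meridian $\mu$ and longitude $\lambda$, then the
based colorings are the homomorphisms $\rho:\pi\to G$ with $\rho(\mu)=m$. The
transport along the long knot is $\rho(\lambda)$ times a power of $m$. Put
$$N_{G,m}(K)=\sum_\rho 1,\qquad
P_{G,m}(K)=\sum_\rho\rho(\lambda)\in{\bf Z}[G].$$
The second sum is the {\it coloring polynomial} of \cite{Eis}.

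We call $(G,m)$ a {\it coloring group} if the conjugacy class of $m$ generates
$G$. That class is then a connected quandle, and $G=G'\langle m\rangle$, where
$G'$ is the commutator subgroup. For arbitrary $(G,m)$, replace $G$ by the
normal closure of $m$, and repeat until the group no longer changes. The
result $H$ is the {\it core} of $(G,m)$. It is subnormal in $G$, and it is the
largest subgroup for which $(H,m)$ is a coloring group. Every based coloring
takes its values in $H$, so $P_{G,m}=P_{H,m}$.
}\end{sect}

\begin{sect}{\bf Definition.\ }{\rm
The last term $Z_\infty(H)$ of the upper central series of a finite group $H$
is its {\it hypercenter}. The quotient $H/Z_\infty(H)$ has trivial center. We
call $H$ {\it quasi-metabelian} if $H''\subset Z_\infty(H)$. This means that
$[H'',H,\ldots,H]=1$ for sufficiently many copies of $H$. Hence the property
passes to subgroups, quotients and central extensions.
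}\end{sect}

In the following theorems the group, quandle and cocycle are fixed, and the
input is a knot diagram. Hardness refers to polynomial time Turing reductions.

\begin{sect}{\bf Theorem.\ }\label{groupthm}
Let $G$ be a finite group, let $m\in G$, and let $H$ be the core of $(G,m)$.
\begin{enumerate}
\item If $H$ is quasi-metabelian, then $P_{G,m}$ and $N_{G,m}$ are computable
in polynomial time.
\item Otherwise $N_{G,m}$ is $\#${\rm P}-complete.
\end{enumerate}
\end{sect}

\begin{sect}{\bf Theorem.\ }\label{quandlethm}
Let $X$ be a finite quandle, and let $\phi$ be a $2$-cocycle of $X$ with
values in a finite abelian group.
\begin{enumerate}
\item If every connected subquandle of $X$ is an iterated covering of an
Alexander quandle, then $\Col_X$ and $\Phi_\phi$ are computable in polynomial
time.
\item Otherwise $\Col_X$ is $\#${\rm P}-complete and $\Phi_\phi$ is
$\#${\rm P}-hard.
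\end{enumerate}
\end{sect}

Membership in $\#$P is clear, since a coloring can be checked one crossing at
a time. We need two results from complexity theory.

\begin{sect}{\bf Theorem \cite{CCLL}.\ }\label{gauss}
Fix $e\geq1$. Given $n$ and a quadratic polynomial $f$ in $n$ variables with
integer coefficients, the sum
$\sum_{x\in({\bf Z}/e)^n}\exp(2\pi\sqrt{-1}\,f(x)/e)$ can be evaluated
exactly in polynomial time.
\end{sect}

\begin{sect}{\bf Theorem \cite{BG}.\ }\label{bg}
Fix a symmetric matrix $B$ with positive rational entries and rank at least
$2$, indexed by a finite set $S$. It is $\#${\rm P}-hard to compute, for a
finite graph $\Gamma$ with multiple edges allowed, the partition function
$$Z_B(\Gamma)=\sum_{\sigma:V(\Gamma)\to S}\ \prod_{uv\in E(\Gamma)}
B(\sigma(u),\sigma(v)).$$
\end{sect}

We apply the second theorem in the following form.

\begin{sect}{\bf Lemma.\ }\label{spin}
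Let $g$ be a map from a finite set $S$ onto a group, and let $w$ be a positive
rational class function on that group. Suppose that
$w(a)w(a^{-1})\neq w(1)^2$ for some $a$. Then $Z_B$ is $\#${\rm P}-hard for
$B(s,s')=w(g(s)g(s'))$.
\end{sect}
{\it Proof.\/}
The matrix is symmetric because $w$ is a class function. Two rows lying over
$1,a$ and two columns lying over $1,a^{-1}$ give the non-zero minor
$w(1)^2-w(a)w(a^{-1})$. $\Box$

\section{Computations with Burau Matrices}
\label{burausec}

The image of $m$ in a quotient group is again written $m$.

\begin{sect}{\bf Lemma.\ }\label{central}
If $Z$ is a central subgroup of $G$, then each based coloring of a knot by
$(G/Z,m)$ has exactly one lift to a based coloring by $(G,m)$. The lift is
computable in polynomial time.
\end{sect}
{\it Proof.\/}
Conjugation by an element of $G$ depends only on its class in $G/Z$. So the
given coloring tells us how to carry the color $m$ along the long knot. This
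produces the only possible lift, and its two ends agree. $\Box$

\begin{sect}{\bf Notation.\ }{\rm
Let $(G,m)$ be a coloring group, and let $C$ be the class of $m$. Let $L$ be a
normal subgroup of $G$ contained in the center $Z(G')$ of $G'$. We write $L$
additively. All elements of $C$ act on $L$ by the same automorphism $Tz=z^m$,
which makes $L$ an Alexander quandle. The action $v\mapsto v\beta$ of a braid
on $L^k$ is multiplication by its Burau matrix. For $y\in C^k$ and $v\in L^k$,
put $y^v=(y_1^{v_1},\ldots,y_k^{v_k})$.
}\end{sect}

\begin{sect}{\bf Lemma.\ }\label{burau}
For every braid $\beta$ we have $(y^v)\beta=(y\beta)^{v\beta}$. If $1-T$ is
invertible on $L$ and $x\in C$, then $z\mapsto x^z$ is a bijection from $L$ to
the coset $xL$.
\end{sect}
{\it Proof.\/}
For $x,y\in C$ and $a,b\in L$,
$$x^a*y^b=x^{ab^{-1}yb}=(x*y)^{T(a-b)+b}=(x*y)^{a*b}.$$
The second assertion follows from $x^z=x\cdot((1-T)z)$. $\Box$

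\begin{sect}{\bf Lemma.\ }\label{meta}
Let $(G,m)$ be a coloring group, and put $V=G'/G''$. The map $v\mapsto m^v$
identifies the Alexander quandle $V$ with the class of $m$ in $G/G''$. Hence
the based colorings of a knot $K$ by $(G/G'',m)$ form an abelian group $W(K)$,
defined by linear equations in one unknown from $V$ for each arc. For
$a\in\pi'$, the value $f_w(a)\in V$ of the coloring $w$ at $a$ is an additive
function of $w\in W(K)$.
\end{sect}
{\it Proof.\/}
The subgroup $(1-T)V$ is normal in $G/G''=V\langle m\rangle$, and the quotient
is abelian. So $1-T$ is surjective on $V$, hence invertible, and
Lemma~\ref{burau} applies. Write $a$ as a word of exponent sum zero in the
Wirtinger generators. Substitute $m\cdot((1-T)v_j)$ for the $j$th generator
and move the powers of $m$ to the left. What remains is a
${\bf Z}[T,T^{-1}]$-linear combination of the $v_j$. $\Box$

\begin{sect}{\bf Proposition.\ }\label{easy}
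If $(G,m)$ is a quasi-metabelian coloring group, then $P_{G,m}$ is computable
in polynomial time.
\end{sect}
{\it Proof.\/}
Since $G/G'$ is cyclic, every term of the lower central series of $G$ after
the first is $G'$. In any group the $n$th lower central term centralizes the
$n$th upper central term. Thus $G'$ centralizes $Z_\infty(G)$, and so it
centralizes $G''$. The commutator therefore defines a bilinear map
$V\times V\to G''$.

The intersections of $G''$ with the upper central series of $G$ form a series
with central factors. By Lemma~\ref{central}, each $w\in W(K)$ has a unique
lift $\rho_w$ to $(G,m)$, and $q(w)=\rho_w(\lambda)$ is computable from $w$ in
polynomial time. A Seifert surface expresses $\lambda$ as $\prod_j[a_j,b_j]$
with $a_j,b_j\in\pi'$. Writing $G''$ additively, we obtain
$$q(w)=\sum_j\,[f_w(a_j),f_w(b_j)].$$
By Lemma~\ref{meta}, $q$ is the restriction to the diagonal of a bilinear map
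on $W(K)$.

Put $e=|G|$. Linear algebra over ${\bf Z}/e$ gives the order of $W(K)$ and
generators $w_1,\ldots,w_n$ in polynomial time. We have
$$q\Big(\sum_i x_iw_i\Big)=\sum_i x_i^2q(w_i)
+\sum_{i<j}x_ix_j\big(q(w_i+w_j)-q(w_i)-q(w_j)\big),$$
and all these coefficients can be computed. As $x$ runs through
$({\bf Z}/e)^n$, each element of $W(K)$ occurs $e^n/|W(K)|$ times. Hence
Theorem~\ref{gauss} evaluates $\sum_w\chi(q(w))$ for each character $\chi$ of
$G''$. Fourier inversion on the fixed group $G''$ gives the coefficients of
$P_{G,m}(K)$. $\Box$

\vspace{3mm}

This proves part 1 of Theorem~\ref{groupthm}.

\section{Color Periods and Test Knots}
\label{periodsec}

\begin{sect}{\bf Definition.\ }\label{rack}{\rm
Extending the terminology of \cite{CJKS}, we call the order of a braid
$\beta\in B_k$ as a permutation of $X^k$ its {\it color period} for the finite
rack $X$.

To record transports, we use the rack $\widetilde G=G\times G$ with operation
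$$(x,h)*(y,h')=(x^y,hy).$$
Self-distributivity is the identity $hyz=hzy^z$. When a braid acts on
$\widetilde G^k$, the first coordinates form a coloring by $G$, and the second
coordinate of each string is multiplied on the right by its transport.
}\end{sect}

\begin{sect}{\bf Lemma.\ }\label{test}
Let $G$ be a finite group, $Y$ a finite connected quandle, and $s\geq1$. There
are $k\geq s$ and $\gamma\in B_k$ with the following properties.
\begin{enumerate}
\item[\rm(a)] The closure of $\gamma$ is a knot $J$.
\item[\rm(b)] Every vector in $Y^s$ is the initial segment of a vector in
$Y^k$ fixed by $\gamma$.
\item[\rm(c)] The color period of $\gamma$ for $G$ is prime to $|G|$.
\item[\rm(d)] In every coloring of the closure of $\gamma$ by $G$, the
transport once around the knot is $1$.
\end{enumerate}
\end{sect}
{\it Proof.\/}
A finite product of finite connected quandles is connected. Indeed, if $b$
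differs from $a$ in only one coordinate, then so does $a*b$, and so the
coordinates can be changed one at a time. Let $Q$ be the product of copies of
$Y$ indexed by $Y^s$. Its elements are the functions $Y^s\to Y$. Let
$x_1,\ldots,x_s\in Q$ be the projections.

Form a vector $x\in Q^k$ that begins with $x_1,\ldots,x_s$, continues with a
list of all elements of $Q$, and ends with a {\it block} of $|\Inn Q|$ equal
entries. By repeating entries in the list, we arrange that $k$ is prime to
$|G|$.

When the block passes over a strand, neither the block nor the strand changes
color. When it passes from left to right under a strand of color $a$, its
color is changed by $R_a$. All elements of $Q$ occur outside the block, and
$Q$ is connected. So for each strand $i$ outside the block there is a braid
$\delta$ that brings the block immediately to the left of that strand and
gives it the color of that strand, without changing the colors outside the
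block. The generator $\sigma$ that crosses strand $i$ with the last strand of
the block fixes $x\delta$. Then $\delta\sigma\delta^{-1}$ fixes $x$ and
induces the transposition $(i\ k)$. The generators inside the block also fix
$x$. Hence the stabilizer of $x$ maps onto the symmetric group. Choose a braid
$\beta$ in this stabilizer that induces a $k$-cycle.

Put $\gamma=\beta^{|G|^t}$, with $t$ so large that the color period $d$ of
$\gamma$ for $\widetilde G$ is prime to $|G|$. Since $k$ is prime to $|G|$,
the braid $\gamma$ still induces a $k$-cycle. This is (a). Evaluating the
entries of $x$ at a point of $Y^s$ gives a fixed vector that begins with that
point, which is (b). Since $G$ is a quotient of the rack $\widetilde G$, we
have (c).

Finally let $y\in G^k$ be fixed by $\gamma$, and let $l_i$ be the transport
once around the knot from the top of strand $i$. The pure braid $\gamma^k$
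sends $((y_i,h_i))_i$ to $((y_i,h_il_i))_i$. Since $\gamma^{kd}$ acts
trivially, $l_i^d=1$. As $d$ is prime to $|G|$, we get $l_i=1$. $\Box$

\vspace{3mm}

We call $J$ a {\it test knot}. It is chosen once for each group, so its size
affects only the constants in the reductions below.

\section{Computations with Networks}
\label{netsec}

In this section $(G,m)$ is a coloring group, $C$ is the class of $m$, and
$r=|G|^2$. We fix a braid $\gamma\in B_k$, with $k>r$, whose closure is a knot
$J$.

\begin{sect}{\bf Lemma.\ }\label{products}
The set of products of $r$ elements of $C$ is $G'$.
\end{sect}
{\it Proof.\/}
Such a product is congruent to $m^r=1$ modulo $G'$. Conversely, the elements
$xy^{-1}=xy^{|G|-1}$ with $x,y\in C$ lie in $G'$ and generate a normal
subgroup with cyclic quotient. So they generate $G'$. The identity is one of
them, so every element of $G'$ is a product of exactly $|G|$ of them. $\Box$

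\begin{sect}{\bf Definition.\ }{\rm
A {\it bundle} is a set of adjacent parallel strands with the same
orientation. Its {\it total color} is the product of its colors, read from
left to right when it points downward. A strand that passes under a bundle is
conjugated by the total color or by its inverse, according to its direction.

A {\it string link diagram} consists of strings running from the top of a
rectangle to the bottom, each ending below its starting point. Its {\it
$n$-parallel} is obtained by replacing each string by a bundle of $n$ strands,
parallel in the plane.
}\end{sect}

\begin{sect}{\bf Lemma.\ }\label{cable}
Prescribe the initial colors of the $n$-parallel of a string link diagram $D$.
Taking total colors is a bijection from the colorings of the parallel with
these initial colors to the colorings of $D$ with the resulting initial
colors. Each strand of the parallel has the same transport as the
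corresponding string of $D$.
\end{sect}
{\it Proof.\/}
Where one bundle passes under another, each of its colors is conjugated by the
total color of the upper bundle or by its inverse. The same then holds for its
total color. So we obtain a coloring of $D$ with the same transports.
Conversely, a coloring of $D$ prescribes these conjugations, and so carries
the initial colors along each bundle in a unique way. The total colors
obtained are the given colors of $D$, and hence all crossing rules hold.
$\Box$

\begin{sect}{\bf Definition.\ }{\rm
A {\it box} is a string link diagram with the following property: in every
coloring by $G$ whose initial colors lie in $G'$, all transports lie in
$Z(G')$.

A {\it network} consists of a non-empty finite set of {\it sites}, a {\it
type} $i(p)\in\{2,\ldots,k-r+1\}$ for each site $p$, a finite list of boxes,
and an assignment of a site to each string of each box. It determines a knot
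diagram as follows.
\begin{enumerate}
\item For each site, of type $i$ say, draw $\gamma$ and close strands
$2,\ldots,k$ by nested arcs on the right. The closing arcs numbered
$i,\ldots,i+r-1$ form the {\it marked bundle} of the site.
\item For each box, draw its $r$-parallel and close all its bundles by nested
bundles on the right. The diagrams of the sites and boxes lie in disjoint
disks.
\item Join the open ends of the sites one after another, by arcs outside the
disks, to form a connected sum of copies of $J$. The base arc is the incoming
end of one site.
\item For each string of each box, draw a path from the outer side of its
closing bundle to the outer side of the marked bundle of its site. In these
two disks the path crosses just the closing arcs that lie further out. It
avoids the other disks, and different paths meet only outside the disks. Cut
the two bundles at the ends of the path, and rejoin them by two oppositely
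oriented bundles running side by side along it. We call this pair a {\it
band}. Each band passes over everything drawn before it.
\end{enumerate}
All closing arcs turn in the same sense, so the bands are flat and respect the
orientations. Each strand of each parallel is spliced once into the connected
sum. Hence the result is a knot. If the boxes come from a fixed finite list,
then the diagram has at most quadratically many crossings in the size of the
network, and it can be drawn in polynomial time.
}\end{sect}

For $y\in C^k$ put $g_i(y)=y_iy_{i+1}\cdots y_{i+r-1}\in G'$. For $z\in Z(G')$
let $d_i(z)\in Z(G')^k$ have the entry $z$ in positions $i,\ldots,i+r-1$ and
the identity elsewhere. Conjugation by $d_i(z)$ changes neither $g_i(y)$ nor
the product of all entries of $y$.

\begin{sect}{\bf Proposition.\ }\label{network}
The based colorings by $(G,m)$ of the knot of a network correspond bijectively
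to the following data:
\begin{enumerate}
\item for each site $p$, a vector $y(p)\in C^k$ with first entry $m$;
\item for each box, a coloring by $G$ in which every string assigned to $p$
has initial color $g_{i(p)}(y(p))$.
\end{enumerate}
These data are subject to the equations
\begin{equation}\label{site}
\big(y(p)\gamma\big)^{d_{i(p)}(z_p)}=y(p),
\end{equation}
where $z_p\in Z(G')$ is the product of the transports of the strings assigned
to $p$.
\end{sect}
{\it Proof.\/}
Take a based coloring. The diagram is a knot, so all colors lie in $C$, and
every bundle of $r$ strands has total color in $G'$. By Lemma~\ref{cable} and
the definition of a box, each bundle leaves a box with its colors conjugated
by an element of $Z(G')$. In particular its total color is unchanged.

Call a band {\it transparent} if its two sides have the same total color. This
condition holds all along the band if it holds at one place, because passing
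under a strand conjugates both sides alike. A strand that passes under a
transparent band comes out with its original color. The innermost closing
bundle of a box passes under nothing, so its band is transparent. The next
closing bundle passes only under that band, so its band is transparent too.
Continuing outward, we see that all bands are transparent. Hence crossings
with bands have no net effect on any color.

Let $y(p)$ be the vector at the top of $\gamma$ at the site $p$. On its way
from the bottom of $\gamma$ to the top, the marked bundle passes through the
strings assigned to $p$. It keeps its total color, and its colors are
conjugated altogether by $z_p$. This gives the colorings in item 2, and it
gives (\ref{site}) in positions $2,\ldots,k$. The entries of the two sides of
(\ref{site}) have the same product, so the first entries agree as well. Thus
the open strand leaves each site with the color with which it entered, and
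this color is $m$ at every site.

Conversely, suppose that the data are given. The vectors $y(p)$ color the
braids. Carry each marked bundle through its boxes, using the given transports
and Lemma~\ref{cable}. The bands are then transparent, the short arcs under
them receive uniquely determined colors, and (\ref{site}) says that the
coloring closes up. The two constructions are inverse to each other. $\Box$

\section{Non-nilpotent Commutator Subgroups}
\label{nonnilsec}

\begin{sect}{\bf Proposition.\ }\label{nonnil}
If $(G,m)$ is a coloring group and $G'$ is not nilpotent, then $N_{G,m}$ is
$\#${\rm P}-hard.
\end{sect}
{\it Proof.\/}
If the core of $(G,a)$ is $\langle a\rangle$, then $\langle a\rangle$ is a
subnormal nilpotent subgroup, so it lies in the Fitting subgroup of $G$. Since
$G'$ is not nilpotent, some $a\in G'$ has a larger core. The class $C_a$ of
$a$ in this core is a connected quandle with at least two elements.

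Let $C$ and $r$ be as in Section~\ref{netsec}. Choose $\gamma$ and $J$ by
Lemma~\ref{test}, with $Y=C\times C_a$ and $s=r+1$. For $h\in G'$ put
$$w(h)=N_{G,h}(J).$$
This is a class function. It is at least $1$ because of the constant coloring,
and $w(1)=1$. Property (b) gives $w(a)\geq2$. Hence $w(a)w(a^{-1})>w(1)^2$.

Let $D$ be the $2$-parallel of the long knot obtained by closing strands
$2,\ldots,k$ of $\gamma$. By Lemma~\ref{cable} and property (d), $D$ has
exactly $w(hh')$ colorings with initial colors $h,h'\in G'$, and in each of
them both transports are $1$. So $D$ is a box.

Given a graph $\Gamma$, form a network with one site of type $2$ for each
vertex. For each edge $uv$ take a copy of $D$, with its strings assigned to
$u$ and $v$. Let $K_\Gamma$ be the knot of this network, and put
$$S=\{y\in C^k: y\gamma=y,\ y_1=m\}.$$
Every $z_p$ is trivial, so Proposition~\ref{network} gives
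$$N_{G,m}(K_\Gamma)=\sum_{\sigma:V(\Gamma)\to S}\ \prod_{uv\in E(\Gamma)}
w\big(g_2(\sigma(u))\,g_2(\sigma(v))\big).$$
By (b) and Lemma~\ref{products}, $g_2$ maps $S$ onto $G'$. Now apply
Lemma~\ref{spin}. $\Box$

\section{Nilpotent Commutator Subgroups}
\label{nilsec}

When $G'$ is nilpotent, the function $w$ of the preceding section is constant.
We use instead a box with non-trivial transports, and we compute their effect
with Burau matrices.

\begin{sect}{\bf Notation.\ }\label{nilnot}{\rm
Let $(G,m)$ be a coloring group with trivial center, and suppose that $G'$ is
nilpotent of class $c\geq2$. Put $V=G'/G''$, and let $M$ be the last
non-trivial term of the lower central series of $G'$. Then
$M\subset G''\cap Z(G')$, and $M$ is generated by the iterated commutators
$[h_1,\ldots,h_c]$ of elements of $G'$. An element of $M$ fixed by $T$ is
central in $G$. Hence $1-T$ is invertible on $M$.

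Let $C$ and $r$ be as in Section~\ref{netsec}. Choose $\gamma\in B_k$ and $J$
by Lemma~\ref{test}, with $Y=C\times M$ and $s=r+1$. For an Alexander quandle
$L$, let $\Fix(L^k)$ be the subgroup of $L^k$ fixed by $\gamma$. For each type
$i$ define a subgroup
$$M_i=\{z\in M: d_i(z)\in M^k(1-\gamma)\}.$$
For $a\in V$ and $z\in M$, let $n_i(a,z)$ be the number of $y\in C^k$ such
that
$$y_1=m,\qquad (y\gamma)^{d_i(z)}=y,\qquad g_i(y)G''=a.$$
}\end{sect}

\begin{sect}{\bf Lemma.\ }\label{lift}
Let $H$ be a quotient of $G$, and let $L\subset Z(H')$ be a normal subgroup of
$H$ on which $1-T$ is invertible. Let $\bar y$ be the color vector of a based
coloring of $J$ by $(H/L,m)$, and let $u\in L^k$. The number of lifts
$y\in H^k$ of $\bar y$ with $y_1=m$ and $(y\gamma)^u=y$ is $|\Fix(L^k)|/|L|$
if $u\in L^k(1-\gamma)$, and is zero otherwise.
\end{sect}
{\it Proof.\/}
By Lemma~\ref{burau}, the lifts of $\bar y$ form an affine space over $L^k$ on
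which $\gamma$ acts by an affine map. By property (c), the order of this map
is prime to $|L|$. So the average of an orbit is defined, and it is a fixed
lift $x$. After conjugating all entries by one element of $L$, we may assume
that $x_1=m$.

The required lifts are the vectors $x^v$ with $v(1-\gamma)=u$ and $v_1=0$. The
solutions of the first equation, if there are any, form a coset of
$\Fix(L^k)$. This subgroup contains the constant vectors, so the proportion of
solutions with $v_1=0$ is $1/|L|$. $\Box$

\begin{sect}{\bf Lemma.\ }\label{uniform}
For each type $i$ there is a subgroup $V_i\subset V$ such that
$$n_i(a,z)=\left\{\begin{array}{ll}
N_{G,m}(J)/|V_i| & \mbox{if $a\in V_i$ and $z\in M_i$,}\\
0 & \mbox{otherwise.}\end{array}\right.$$
Moreover $V_2=V$, and there is a type $i_0$ with $M_{i_0}\neq M$.
\end{sect}
{\it Proof.\/}
Since $M\subset G''$, the class of $g_i(y)$ in $V$ depends only on $y$ modulo
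$M$. Lemma~\ref{lift} with $L=M$ shows that $n_i(a,z)$ equals $n_i(a,0)$ for
$z\in M_i$ and vanishes for other $z$.

Refine the part of the lower central series of $G'$ between $G''$ and $1$ to a
maximal chain of normal subgroups of $G$. Each factor $L$ is a minimal normal
subgroup of a quotient $H$ of $G$, and it lies in $Z(H')$. The elements of $L$
fixed by $T$ are central in $H$. So either $L$ is central or $1-T$ is
invertible on $L$. Apply Lemma~\ref{central} in the first case, and
Lemma~\ref{lift} with $u=0$ in the second. It follows that all elements of the
group $W(J)$ have the same positive number of lifts to $(G,m)$.

The element $g_i(y)=g_i(y)m^{-r}$ is the value of the coloring at a fixed
element of $\pi'$. By Lemma~\ref{meta}, its class in $V$ defines a
homomorphism $W(J)\to V$. Let $V_i$ be the image. The formula for $n_i$
follows. Property (b) and Lemma~\ref{products} give $V_2=V$.

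There are $k-r$ types. The map $(z_i)_i\mapsto\sum_i d_i(z_i)$ from $M^{k-r}$
to $M^k$ is injective, as one sees by looking at the first non-zero $z_i$. If
$M_i=M$ for all $i$, then the image of $1-\gamma$ has at least $|M|^{k-r}$
elements, and so $|\Fix(M^k)|\leq|M|^r$. But (b) gives
$|\Fix(M^k)|\geq|M|^{r+1}$. $\Box$

\begin{sect}{\bf Lemma.\ }\label{brunn}
There is a pure braid $b$, with strings numbered $0,\ldots,c$, that has the
following properties for initial colors $h_0,\ldots,h_c\in G'$. The transport
$l_j$ of string $j$ lies in $M$. It does not depend on $h_j$, and it is a
multilinear function of the classes in $V$ of the other $c$ colors.
Furthermore $l_0=[h_1,\ldots,h_c]$.
\end{sect}
{\it Proof.\/}
Let $\alpha_j$ be the pure braid in which string $0$ moves to the right over
strings $1,\ldots,j-1$ and under string $j$, and then returns over all of
them. Put $b=[\alpha_1,\ldots,\alpha_c]$. Color $b$ by the free group $F$ on
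the initial colors $x_0,\ldots,x_c$. The transports are elements $l_j\in F$.
They depend only on the braid, by the rack action of Definition~\ref{rack}.

Setting $x_i=1$ has the same effect on the other strings as deleting string
$i$. Deleting any one string makes $b$ trivial. So $l_j$ becomes $1$ when any
$x_i$ with $i\neq j$ is set to $1$. In the Magnus expansion
$x_i\mapsto1+\xi_i$ \cite[Chapter 5]{MKS}, every non-constant monomial of
$l_j$ therefore contains all $c$ variables $\xi_i$ with $i\neq j$. Hence $l_j$
lies in the $c$th lower central term of $F$. Modulo the next term, it is a
product of $c$-fold commutators and their inverses, each containing every
$x_i$ with $i\neq j$ exactly once. Since $G'$ has class $c$, this proves all
assertions but the last.

When $x_0=1$, the colors of strings $1,\ldots,c$ never change, and each
$\alpha_j^{\pm1}$ contributes $x_j^{\pm1}$ to the transport of string $0$.
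This gives the formula for $l_0$. $\Box$

\begin{sect}{\bf Proposition.\ }\label{nil}
Under the assumptions of \ref{nilnot}, $N_{G,m}$ is $\#${\rm P}-hard.
\end{sect}
{\it Proof.\/}
Let $\widehat M$ be the character group of $M$, and let $M_i^\perp$ be the
subgroup of characters that are trivial on $M_i$. Put
$$\Omega=V\times\widehat M,\qquad \Omega_i=V_i\times M_i^\perp,$$
and write these groups additively. For $s_j=(a_j,\chi_j)\in\Omega$ define
$$\Psi(s_0,\ldots,s_c)=\prod_{j=0}^c\chi_j\big(l_j(a_0,\ldots,a_c)\big).$$
The $j$th factor is a character in the variable $\chi_j$ and is independent of
$a_j$. Every other factor is a character in the variable $a_j$ and is
independent of $\chi_j$. Thus $\Psi$ is a character of $\Omega$ in each
variable separately.

By Lemma~\ref{brunn}, $b$ is a box. Given a graph $\Gamma$, take a site of
type $2$ for each vertex. For each edge $e=uv$, add a site $e_0$ of type $i_0$
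and sites $e_1,\ldots,e_{c-1}$ of type $2$. Add also two copies of $b$, with
their strings assigned to
$$(e_0,\ldots,e_{c-1},u)\quad\mbox{and}\quad(e_0,\ldots,e_{c-1},v).$$
Let $K_\Gamma$ be the knot of this network. The number of sites is
$n=|V(\Gamma)|+c|E(\Gamma)|$.

A braid has exactly one coloring with given initial colors. Its transports
here depend only on the classes $a_p\in V$ of the elements $g_{i(p)}(y(p))$.
So Proposition~\ref{network} gives
$$N_{G,m}(K_\Gamma)=\sum_{(a_p)}\ \prod_p n_{i(p)}(a_p,z_p),$$
where $z_p\in M$ is the sum of the transports of the strings assigned to $p$.
The indicator function of $M_i$ is the average of the characters in
$M_i^\perp$. Substituting this into Lemma~\ref{uniform}, we find that
$N_{G,m}(K_\Gamma)/N_{G,m}(J)^n$ is the average, over all choices of
$s_p\in\Omega_{i(p)}$, of
$$\prod_{e=uv}\Psi(s_{e_0},\ldots,s_{e_{c-1}},s_u)\,
\Psi(s_{e_0},\ldots,s_{e_{c-1}},s_v)
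=\prod_{e=uv}\Psi(s_{e_0},\ldots,s_{e_{c-1}},s_u+s_v).$$
For $s\in\Omega_2$, let $w(s)$ be the average of $\Psi(s_0,\ldots,s_{c-1},s)$
over $s_0\in\Omega_{i_0}$ and $s_1,\ldots,s_{c-1}\in\Omega_2$. Then
\begin{equation}\label{partition}
N_{G,m}(K_\Gamma)=\frac{N_{G,m}(J)^n}{|\Omega_2|^{|V(\Gamma)|}}
\sum_{\sigma:V(\Gamma)\to\Omega_2}\ \prod_{uv\in E(\Gamma)}
w(\sigma(u)+\sigma(v)).
\end{equation}

Average first over $s_0$. This shows that $w(s)$ is the proportion of tuples
$(s_1,\ldots,s_{c-1})$ for which the character
$\Psi(\,\cdot\,,s_1,\ldots,s_{c-1},s)$ is trivial on $\Omega_{i_0}$. Since
$c\geq2$, the variable $s_1$ is present, and every tuple with $s_1=0$ has this
property. Hence $w$ is rational, $0<w(s)\leq1$, and $w(0)=1$.

Since $M_{i_0}\neq M$, there is a non-trivial character
$\chi\in M_{i_0}^\perp$. There are $h_1,\ldots,h_c\in G'$ with
$\chi([h_1,\ldots,h_c])\neq1$. Let $s_0=(0,\chi)\in\Omega_{i_0}$. For
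$j\geq1$, let $s_j$ consist of the class of $h_j$ and the trivial character.
These lie in $\Omega_2$ because $V_2=V$. We have
$$\Psi(s_0,\ldots,s_c)=\chi([h_1,\ldots,h_c])\neq1,$$
so $w(s_c)<1$. Therefore $w(s_c)w(-s_c)<w(0)^2$, and Lemma~\ref{spin} applies
to the sum in (\ref{partition}). $\Box$

\vspace{3mm}

\noindent{\it Proof of Theorem~\ref{groupthm}.\/}
Part 1 is Proposition~\ref{easy}. Suppose that the core $H$ is not
quasi-metabelian. By Lemma~\ref{central}, replacing $G$ by $H/Z_\infty(H)$
does not change $N_{G,m}$. Then $(G,m)$ is a coloring group with trivial
center, and $G'$ is not abelian. Apply Proposition~\ref{nonnil} if $G'$ is not
nilpotent, and Proposition~\ref{nil} if it is. $\Box$

\section{Complexity and Cocycle Invariants}
\label{quandlesec}

Let $X$ be a finite quandle. For $x\in X$, let $H_x$ be the core of
$(\Inn X,R_x)$, and put $N_x=N_{\Inn X,R_x}$. The colorings of a long knot by
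$X$ with initial color $x$ correspond bijectively to the based colorings
$\rho$ by $(\Inn X,R_x)$. In one direction we replace each color $y$ by $R_y$.
In the other we carry $x$ along the knot, using the group colors of the
over-arcs. The terminal color is $x\rho(\lambda)$.

\begin{sect}{\bf Lemma.\ }\label{criterion}
The following conditions are equivalent.
\begin{enumerate}
\item Every $H_x$ is quasi-metabelian.
\item For every connected subquandle $Y$ of $X$, the group $\Inn Y$ is
quasi-metabelian.
\item Every connected subquandle of $X$ is an iterated covering of an
Alexander quandle.
\end{enumerate}
\end{sect}
{\it Proof.\/}
We use the identity $R_{yh}=h^{-1}R_yh$. The orbit $Y=xH_x$ is a connected
subquandle, and the maps $R_y$ with $y\in Y$ generate $H_x$. The restriction
$H_x\to\Inn Y$ is onto, and its kernel is central by the identity. So 2
implies 1. If $Y$ is any connected subquandle containing $x$, then the maps
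$R_y$ with $y\in Y$ generate a coloring group. It is contained in $H_x$ and
maps onto $\Inn Y$. So 1 implies 2.

By the same identity, a covering induces a central extension of inner
automorphism groups. The inner automorphism group of an Alexander quandle
consists of maps $v\mapsto T^jv+u$, so it is metabelian. Thus 3 implies 2.
Conversely, a connected quandle $Y$ covers the conjugacy class
$\{R_y:y\in Y\}$ in $\Inn Y$. A conjugacy class covers its image modulo the
center of the group. If $\Inn Y$ is quasi-metabelian, then repeating this step
leads to the generating class of a metabelian coloring group. That class is an
Alexander quandle by Lemma~\ref{meta}. $\Box$

\vspace{3mm}

The number $\Col_X$ mixes the contributions of different base colors, and it
imposes a condition on the longitude. Connected sums remove both difficulties.

\begin{sect}{\bf Lemma.\ }\label{separate}
Let $U$ be a homomorphism from the monoid of knots under connected sum to the
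monoid of integer matrices of a fixed size. Suppose that $U(K)v=N(K)v$ for all
$K$, where $v$ is a fixed non-zero integer vector. Then there are finitely
many knots $K_j$ and rational numbers $c_j$ such that, for all $K$,
$$N(K)=\sum_j c_j\tr U(K\#K_j).$$
\end{sect}
{\it Proof.\/}
The matrices $U(K)$ commute, so they can be made simultaneously triangular
over ${\bf C}$, with $v$ as the first basis vector. Hence
$\tr U=\sum_\psi n_\psi\psi$, where the $\psi$ are distinct multiplicative
functions on the monoid, the $n_\psi$ are positive integers, and $N$ is one of
the $\psi$. Distinct monoid homomorphisms to $({\bf C},\times)$ are linearly
independent. So there are knots $K_j$ and complex numbers $c_j$ such that
$n_\psi\sum_jc_j\psi(K_j)$ is $1$ for $\psi=N$ and $0$ for the other $\psi$.
This gives the identity. As $K$ varies, the identity is a system of linear
equations for the $c_j$ with rational coefficients, so it has a rational
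solution. $\Box$

\vspace{3mm}

\noindent{\it Proof of Theorem~\ref{quandlethm}.\/}
Suppose that the conditions of Lemma~\ref{criterion} hold. Let $E=X\times A$
be the quandle defined by $\phi$. As in \cite{CENS}, a coloring of a long knot
by $X$ with initial color $x$ lifts uniquely to a coloring by $E$ with initial
color $(x,1)$. The second coordinate of its terminal color is the product of
the weights. Hence the coefficient of $a$ in $\Phi_\phi(K)$ is the sum over
$x\in X$ of the numbers of colorings by $E$ that start at $(x,1)$ and end at
$(x,a)$. These numbers can be read from the coloring polynomials of the pairs
$(\Inn E,R_{(x,1)})$. Since $E\to X$ is a covering, the core of such a pair
maps into $H_x$ with central kernel. So this core is quasi-metabelian, and
part 1 of Theorem~\ref{groupthm} applies.

Otherwise some $N_x$ is $\#$P-hard, by Lemma~\ref{criterion} and part 2 of
Theorem~\ref{groupthm}. Let $U(K)$ be the matrix whose $(y,y')$ entry counts
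the colorings of the long knot $K$ by $X$ with initial color $y$ and terminal
color $y'$. Then $U$ is multiplicative and $\tr U=\Col_X$. A non-zero entry
has $R_y=R_{y'}$, and row $y$ has sum $N_y(K)$. So the indicator vector of
$\{y:R_y=R_x\}$ is an eigenvector of $U(K)$ with eigenvalue $N_x(K)$. By
Lemma~\ref{separate}, $N_x$ reduces to $\Col_X$, and $\Col_X$ is read from
$\Phi_\phi$. $\Box$

\begin{sect}{\bf Corollary.\ }
Let $G$ be a finite group. If every subgroup $H$ of $G$ that is generated by
one of its own conjugacy classes is quasi-metabelian, then $|\Hom(\pi,G)|$ is
computable in polynomial time from a knot diagram. Otherwise it is
$\#${\rm P}-complete.
\end{sect}
{\it Proof.\/}
The condition says that the core of $(G,m)$ is quasi-metabelian for every $m$.
We have $|\Hom(\pi,G)|=\sum_mN_{G,m}(K)$. Apply Theorem~\ref{groupthm}, and
Lemma~\ref{separate} with the diagonal matrix whose entries are the
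$N_{G,m}(K)$. $\Box$

\begin{sect}{\bf Corollary.\ }
If $X$ satisfies the conditions of Lemma~\ref{criterion}, then the colorings
by $X$ of a knotted $2$-sphere in ${\bf R}^4$ can be counted in polynomial
time from a broken surface diagram. Otherwise this count is
$\#${\rm P}-complete, already for spun knots, and every $3$-cocycle invariant
of $X$ with finite coefficients is $\#${\rm P}-hard.
\end{sect}
{\it Proof.\/}
The peripheral subgroup of a knotted sphere is generated by a meridian. So the
colorings in which a base sheet has color $x$ correspond to the homomorphisms
from the knot group $\pi$ to $H_x$ that send the meridian to $R_x$. We have
$H_1(\pi)={\bf Z}$ and $H_2(\pi)=0$. Hence these homomorphisms lift uniquely
through central extensions once the image of the meridian is chosen. If $H_x$
is quasi-metabelian, we may therefore pass to $H_x/H_x''$, where the equations
along the double curves are linear as in Lemma~\ref{meta}.

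Spinning a long knot diagram gives one sheet for each arc and one double
circle for each crossing. So the spin of $K$ has $\sum_xN_x(K)$ colorings.
Apply Lemma~\ref{separate} with a diagonal matrix, and then
Theorem~\ref{groupthm}. The coefficients of a $3$-cocycle invariant add up to
the number of colorings. $\Box$

\begin{sect}{\bf Examples.\ }{\rm
The symmetric group on four letters is generated by its transpositions. It has
trivial center, and its second commutator subgroup has order $4$. So counting
the colorings of a knot by the quandle of six transpositions is
$\#$P-complete. Here the commutator subgroup is not nilpotent, and
Section~\ref{nonnilsec} applies.

For the nilpotent case, let $P$ be the non-abelian group of order $27$ and
exponent $3$. Every linear automorphism of $P/P'=({\bf Z}/3)^2$ lifts to an
automorphism $m$ of $P$, which acts on $P'$ by the determinant. Put
$G=P\rtimes\langle m\rangle$. If the linear map does not have the eigenvalue
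$1$, then $(G,m)$ is a coloring group and $G'=P$. Two of the Alexander
quandles tabulated in \cite{CJKS} give opposite results.
\begin{center}
\begin{tabular}{|l|c|l|} \hline
Alexander quandle $P/P'$ & action of $m$ on $G''$ & $N_{G,m}$ \\ \hline\hline
$({\bf Z}/3)[T]/(T^2+1)$ & $+1$ & polynomial time \\ \hline
$({\bf Z}/3)[T]/(T^2+T-1)$ & $-1$ & $\#$P-complete \\ \hline
\end{tabular}
\end{center}
}\end{sect}

\begin{sect}{\bf Remark.\ }{\rm
For simple groups the reduction of \cite{KS} is almost parsimonious, and it
also shows that the existence of a non-trivial coloring is NP-complete. Our
reductions concern exact counting, and we make no claim about the existence
problem. Theorems~\ref{groupthm} and \ref{quandlethm} give hardness for links
as well, but the algorithm of Section~\ref{burausec} uses the fact that the
input has one component.
}\end{sect}

\begin{sect}{\bf Question.\ }{\rm
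For which $3$-cocycles of finite Alexander quandles is the state-sum of a
knotted sphere computable in polynomial time?
}\end{sect}

\end{document}
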